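\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frs}{\mathfrak s}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbA}{\mathbb A}
\newcommand{\caO}{\mathcal O}
\newcommand{\caV}{\mathcal V}
\newcommand{\caN}{\mathcal N}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
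\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isomorphisms of enveloping skew fields]{Complex powers of root vectors and the isomorphism problem for enveloping skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simple reflections act on the differential-operator realization of a Verma module through complex powers of root vectors. We study the effect of this action on leading terms with respect to Poisson valuations, and use it to classify the skew fields of fractions of enveloping algebras of complex reductive Lie algebras. Two such skew fields are isomorphic if and only if the Lie algebras have the same dimension, the same rank, and the same simple ideals outside type $A$, counted with multiplicity. These ideals can still be recovered after tensoring with a Weyl algebra. The classification is special to characteristic zero: in every odd characteristic, the enveloping skew field of $\frsp(4)$ is a Weyl skew field.
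\end{abstract}

\maketitle

%
\section{Introduction}
%

The enveloping algebra $U(\frg)$ of a finite dimensional Lie algebra has a skew field of fractions $D(\frg)$. In 1966, Gelfand and Kirillov \cite{GK} proposed to classify these skew fields for algebraic $\frg$. They conjectured that $D(\frg)$ is always a \emph{Weyl skew field} $\Frac(A_m\otimes\bbC[y_1,\ldots,y_s])$, where $A_m$ is the $m$-th Weyl algebra, and proved this for nilpotent Lie algebras and for $\frsl(n)$. For reductive $\frg$, the conjecture would make dimension and rank a complete set of invariants. Alev, Ooms and Van den Bergh \cite{AOV} found non-reductive counterexamples. Premet \cite{Pr} then disproved the conjecture in types $B_n$ $(n\geq3)$, $D_n$ $(n\geq4)$, $E_6$, $E_7$, $E_8$ and $F_4$.

This leaves the classification problem itself: for which reductive $\frg$ and $\frg'$ is $D(\frg)\simeq D(\frg')$? Knowing that neither is a Weyl skew field does not compare them with each other. Premet's obstruction is the non-rationality of the generic coadjoint orbit over the field of invariants, discovered in \cite{CKPR}. That orbit is rational in types $A$, $C$ and $G_2$ \cite{CKPR,AFR}. Its birational type therefore cannot separate, for example, $\frsp(4)\oplus G_2$ from $\frsp(6)\oplus\frsl(2)$, which both have dimension $24$ and rank $4$.

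Our approach comes from the work of Xiao \cite{Xi} on singular vectors, which extends that of Xu \cite{Xu}. There the negative simple root vectors act on a Verma module as differential operators $\eta_\alpha$, and a simple reflection acts by the complex power $\eta_\alpha^{\langle\mu+\rho,\alpha^\vee\rangle}$. The resulting action of the Weyl group is complicated, but on leading terms it is just multiplication by a monomial. We use this idea, rather than the theorems of \cite{Xi}, at the level of symbols. The main point is that the leading term principle holds along every divisor that an isomorphism of skew fields can bring in from infinity. Consequently the line bundles attached to the root lattice extend across all these divisors, compatibly with the Weyl group.

For a complex reductive Lie algebra $\frg$ and $r\geq0$, put
\[
D_r(\frg):=\Frac(U(\frg)\otimes A_r).
\]
Let $\frg^\flat$ be the sum of the simple ideals of $\frg$ that are not isomorphic to any $\frsl(n)$. Isomorphisms of these skew fields are understood to be $\bbC$-linear.

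\smallskip
\noindent{\bf Theorem A.} (Theorem \ref{thmA}) {\it
Let $\frg$ and $\frg'$ be complex reductive Lie algebras. Then $D_r(\frg)\simeq D_{r'}(\frg')$ if and only if
\[
\rk\frg=\rk\frg',\qquad \dim\frg+2r=\dim\frg'+2r',\qquad \frg^\flat\simeq\frg'^\flat .
\]}

The case $r=r'=0$ solves the isomorphism problem. The two algebras of dimension $24$ above have different skew fields. So do $B_6$, $C_6$ and $E_6$, which share dimension and rank. On the other hand, the summand $\frsl(4)\oplus\frsl(4)$ can always be exchanged for $\frsl(5)\oplus\frsl(2)\oplus\frsl(2)$.

The proof also constrains the isomorphisms themselves. Let $K$ be the center of $D_r(\frg)$, and let $\frh^\flat$ and $W^\flat$ be a Cartan subalgebra and the Weyl group of $\frg^\flat$. The Harish-Chandra isomorphism gives a Galois extension
\[
K^\flat:=K\otimes_{S(\frh^\flat)^{W^\flat}}S(\frh^\flat)
\]
of $K$ with group $W^\flat$.

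\smallskip
\noindent{\bf Theorem B.} (Theorem \ref{thmB}) {\it
For any isomorphism $D_r(\frg)\to D_{r'}(\frg')$, the induced map of centers extends to an isomorphism $K^\flat\to K'^\flat$. The resulting isomorphism $W^\flat\to W'^\flat$ is conjugation by a linear isomorphism $\frh^\flat\to\frh'^\flat$.}
\smallskip

The Gelfand--Kirillov conjecture also makes sense in characteristic $p$ (see \cite{Pr}, Section 1.3). Bois \cite{Bo} proved it for $\mathfrak{gl}(n)$, and for $\frsl(n)$ with $p\nmid n$. To our knowledge, no simple algebraic group outside type $A$ was known to have a Lie algebra satisfying it. Our last result supplies one, and shows that Theorem A has no analogue in odd characteristic.

\smallskip
\noindent{\bf Theorem C.} (Theorem \ref{thmC}) {\it
If $k$ is algebraically closed of odd characteristic, then
$D(\frsp(4,k))\simeq\Frac(A_4(k)\otimes k[y_1,y_2])$.}
\smallskip

Several of our tools have earlier sources. The action of the Weyl group on symbols is the birational action of Noumi and Yamada \cite{NY}; see Kuroki \cite{Ku} for its relation to complex powers. Reduction of enveloping skew fields modulo $p$ is due to Premet \cite{Pr}. The Poisson bracket on the center of a reduction was used for Weyl algebras in \cite{BK}, together with degree bounds independent of $p$, and for enveloping algebras in \cite{Ti1}. Comparing Picard groups up to permutation lattices is a standard method of Voskresenskii and of Colliot-Th\'el\`ene and Sansuc \cite{CS}.

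The paper is arranged as follows. Section 2 describes the action of the Weyl group on symbols. In Section 3 we prove the leading term principle and recover $\frg^\flat$ from a Poisson field. Theorems A and B are deduced in Section 4, and Theorem C is proved in Section 5. Section 6 contains the proof of a bound on poles (Lemma \ref{poles}) used in Section 4.

%
\section{Verma modules and Poisson brackets}
%

In this section we introduce the symbols of the root vectors and compute how simple reflections act on them.

\subsection{Generic orbits}
In Sections 2 and 3, $\frg=\bar\frn\oplus\frh\oplus\frn$ is the Lie algebra of a split simply connected semisimple group $G$ over $\mathbb F_p$, and $\frb=\frh\oplus\frn$. We assume that $p>3$, that $p$ does not divide the order of the Weyl group $W$, and that the Killing form $\kappa$ is nondegenerate. The subgroups corresponding to $\bar\frn,\frh,\frn$ are $\bar N,T,N$. Let $e_i,f_i$ be Chevalley generators for the simple roots $\alpha_i$. Write $Q\subset P$ for the root and weight lattices, and $Q^\vee\subset P^\vee$ for the coroot and coweight lattices. Fix representatives $\dot w\in G(\mathbb F_p)$ of the elements of $W$, with $\dot 1=1$ and $\dot s_i$ given by the matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

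Let a finite group $\Gamma$ act on a field $L$ of characteristic $p$. Suppose we are given a surjective homomorphism $\Gamma\to W$, $\gamma\mapsto w_\gamma$, and a regular element $\mu\in\frh\otimes L$ with
\[
\gamma(\mu)=w_\gamma^{-1}\mu\qquad(\gamma\in\Gamma).
\]
The orbit $\caO\simeq G/T$ of $\mu$ is a fiber of the adjoint quotient. Let $X$ be its generic point and put $\ell_a:=\kappa(a,X)$ for $a\in\frg$. These functions generate $L[\caO]$.

\begin{definition}
A \emph{model of type $\frg$} over $(L,\Gamma)$ is an algebra $R=L[\caO][t_1,\ldots,t_s]$, with $\caO$ as above, equipped with an $L$-bilinear Poisson bracket such that $\{\ell_a,\ell_b\}=\ell_{[a,b]}$.
\end{definition}

The basic invariants take $\Gamma$-fixed values at $\mu$. So the action of $\Gamma$ on $L$ extends to $R$, fixing all $\ell_a$ and $t_j$. Put $F:=\Frac R$.

A \emph{frame} is an element $g\in G(F)$ with $\Ad(g)\mu=X$. Any two frames differ by right multiplication by an element of $T(F)$. If $g$ is a frame, then so is
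\[
\gamma*g:=\gamma(g)\dot w_\gamma^{-1}.
\]
This is an action of $\Gamma$ on frames modulo $T(\mathbb F_p)$.

\subsection{Symbols of root vectors}
The map $\bar N\times N\to G/T$ is an open immersion. Hence there is a unique frame of the form $uv$ with $u\in\bar N(F)$ and $v\in N(F)$. Set
\[
Y:=\Ad(v)\mu,\qquad \vf_a:=\kappa(a,Y)\quad(a\in\bar\frn),\qquad \vf_i:=\vf_{f_i}.
\]
Since $\mu$ is regular, $v\mapsto Y$ identifies $N$ with $\mu+\frn$. Thus $(u,Y)$ are coordinates on an open subset of $\caO$, and $\vf_a\neq0$ for $a\neq0$. One can regard $\ell_a$ and $\vf_a$ as the symbols of left and right multiplication by $a$ on a Verma module, identified with $U(\bar\frn)$. The relations suggested by this description are easy to check directly.

\begin{lemma}\label{brackets}
For $a,b\in\bar\frn$ we have $\{\vf_a,\ell_b\}=0$ and $\{\vf_a,\vf_b\}=-\vf_{[a,b]}$.
\end{lemma}

\begin{proof}
Put $\Omega(x,y)=\kappa(Y,[x,y])$ on $\frg\otimes F$. For $\psi\in L(\caO)$, choose $A_\psi\in\frg\otimes F$ with $d\psi=\kappa(\Ad(u)A_\psi,dX)$. Then $\{\psi,\psi'\}=\Omega(A_\psi,A_{\psi'})$. With $\theta=u^{-1}du$, we have $dX=\Ad(u)(dY+[\theta,Y])$, so
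\[
d\psi=\kappa(A_\psi,dY)+\Omega(A_\psi,\theta).
\]
The components of $dY$ and $\theta$ form a basis of the differentials of $L(\caO)$ over $L$. Taking $\psi=\vf_a$ gives
\[
A_{\vf_a}-a\in\frb\otimes F,\qquad \Omega(A_{\vf_a},\bar\frn)=0.
\]
We can take $A_{\ell_b}=\Ad(u)^{-1}b\in\bar\frn\otimes F$, which proves the first formula. Since $\Omega$ vanishes on $\frb\times\frb$,
\[
0=\Omega(A_{\vf_a}-a,A_{\vf_b}-b)=\{\vf_a,\vf_b\}+\vf_{[a,b]}.\qedhere
\]
\end{proof}

\begin{prop}\label{action}
If $w_\gamma=1$, then $\gamma$ fixes $uv$ and all $\vf_a$. If $w_\gamma=s_i$, put $c=\kappa(\mu,[e_i,f_i])\in L^\times$. Then
\begin{align}
\gamma(\vf_a)&=\sum_{k=0}^3\frac1{k!}\Big(\frac{-c}{\vf_i}\Big)^k\vf_{(\ad f_i)^ka}\qquad(a\in\bar\frn),\label{act1}\\
\gamma*(uv)&=uv\,\alpha_i^\vee(-\vf_i/c).\label{act2}
\end{align}
\end{prop}

\begin{proof}
The element $\gamma(uv)$ is the unique element of $\bar N(F)N(F)$ which conjugates $w_\gamma^{-1}\mu$ to $X$. This proves the first assertion.

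Let $w_\gamma=s_i$, and let $x_i(\cdot)$, $y_i(\cdot)$ be the root subgroups of $e_i$, $f_i$. Write $v=x_i(z)v'$, with $v'$ in the product of the other positive root subgroups. The coefficient of $e_i$ in $Y$ is $-z\alpha_i(\mu)$, so $z=-\vf_i/c$. The identity
\[
x_i(z)\dot s_i=y_i(z^{-1})\alpha_i^\vee(z)x_i(-z^{-1})
\]
in $SL_2$ shows that $uv\dot s_i\alpha_i^\vee(z)^{-1}$ lies in $u\,y_i(z^{-1})N(F)$. It conjugates $s_i\mu$ to $X$, so it equals $\gamma(uv)$. This gives (\ref{act2}) and $\gamma(u)=u\,y_i(z^{-1})$. Since $Y=\Ad(u)^{-1}X$, we get $\gamma(\vf_a)=\kappa(\Ad(y_i(z^{-1}))a,Y)$, which is (\ref{act1}).
\end{proof}

\begin{remark}
By Lemma \ref{brackets}, the right side of (\ref{act1}) is $\exp(c\{\log\vf_i,\cdot\})\vf_a$, as in \cite{NY}. It is the semiclassical form of conjugation by a complex power,
\[
\eta_\alpha^c\eta_\beta\eta_\alpha^{-c}=\sum_{k=0}^3\binom ck(\ad\eta_\alpha)^k(\eta_\beta)\,\eta_\alpha^{-k}.
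\]
Formula (\ref{act2}) corresponds to the rule in \cite{Xi} that $s_\alpha$ multiplies a weight vector by a power of $\eta_\alpha$.
\end{remark}

%
\section{Representations of $W$ on divisor classes}
%

In this section we compare two models with the same field of fractions.

\subsection{Valuations and leading terms}
Let $R$ and $R'$ be models of types $\frg$ and $\frg'$ over $(L,\Gamma)$. Assume that they have a common field of fractions $F$, and induce on it the same bracket and the same action of $\Gamma$. Objects attached to $R'$ carry a prime.

Let $\caV_R$ be the set of normalized valuations of $F$ given by the height one primes of $R$, and put $\caV:=\caV_R\cup\caV_{R'}$. The group $\Gamma$ acts on $\caV$ by $\gamma\nu=\nu\circ\gamma^{-1}$. Each $\nu\in\caV$ is trivial on $L$. Its valuation ring $R_\nu$ is a localization of $R$ or $R'$, so it is closed under the bracket.

\begin{definition}
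The pair $(R,R')$ is \emph{tame} if $\nu(\ell_e)>-p$ and $\nu(\ell'_{e'})>-p$ for all $\nu\in\caV$ and all Chevalley generators $e\in\{e_i,f_i\}$, $e'\in\{e'_i,f'_i\}$.
\end{definition}

We assume that the pair is tame for the rest of the section.

\begin{lemma}\label{loglemma}
Let $\nu\in\caV$, and let $d\in F^\times$ satisfy $p\nmid\nu(d)$. If $x,y\in F$ Poisson commute with $d$, then $\nu(\{x,y\})\geq\nu(x)+\nu(y)$.
\end{lemma}

\begin{proof}
We may assume $xy\neq0$. Let $\pi$ be a uniformizer, and put $(x,y)=\pi\{x,y\}/(xy)$ for arbitrary $x,y\in F^\times$. This pairing is alternating and turns products into sums. For units $x,y$ of $R_\nu$, we have $(x,y)\in\pi R_\nu$ and $(\pi,x)\in R_\nu$. Hence the pairing takes values in $R_\nu$, and in general
\[
(x,y)\equiv\nu(x)(\pi,y)-\nu(y)(\pi,x)\pmod\pi.
\]
If $(d,x)=0$, it follows that $(\pi,x)\equiv\nu(x)(\pi,d)/\nu(d)$. The same holds for $y$. Therefore $(x,y)\equiv0\pmod\pi$.
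\end{proof}

For $t\in T(F)$, define $\nu(t)\in Q^\vee$ by $\langle\chi,\nu(t)\rangle=\nu(\chi(t))$ for $\chi\in P$. The next statement is our form of the leading term principle.

\begin{prop}\label{order}
One can assign to every $\nu\in\caV$ and every frame $g$ an element $o_\nu(g)\in P^\vee$ so that
\begin{itemize}
\item[(i)] $o_\nu(gt)=o_\nu(g)+\nu(t)$ for $t\in T(F)$;
\item[(ii)] $o_{\gamma\nu}(\gamma*g)=w_\gamma o_\nu(g)$ for $\gamma\in\Gamma$;
\item[(iii)] $o_\nu(g)=0$ if $g\in G(R_\nu)$.
\end{itemize}
\end{prop}

\begin{proof}
It suffices to define $o_\nu$ on one frame and extend it by (i). For given $\gamma$ and $\nu$, property (ii) then holds for all frames once it holds for one, because
\[
\gamma*(gt)=(\gamma*g)\,\dot w_\gamma\gamma(t)\dot w_\gamma^{-1}.
\]
We divide $\caV$ into three subsets. Each is $\Gamma$-stable, since $\Gamma$ fixes the $\ell_a$.

(1) Suppose that all $\ell_{e_i}$ and $\ell_{f_i}$ lie in $R_\nu$. Taking brackets, we see that $X\in\caO(R_\nu)$. The $T$-torsor $G\to\caO$ is trivial over the local ring $R_\nu$, so there is a frame $g_0\in G(R_\nu)$. It is unique up to $T(R_\nu)$. Put $o_\nu(g_0)=0$. Then (ii) holds because $\gamma*g_0\in G(R_{\gamma\nu})$. Property (iii) holds as well, and it is vacuous in the other two cases.

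(2) Suppose that $\nu(\ell_{f_m})<0$ for some $m$. By tameness, $p\nmid\nu(\ell_{f_m})$. Lemma \ref{brackets} and Lemma \ref{loglemma}, with $d=\ell_{f_m}$, give
\[
\nu(\vf_{[a,b]})\geq\nu(\vf_a)+\nu(\vf_b)\qquad(a,b\in\bar\frn).
\]
Let $w_\gamma=s_i$. Every term of (\ref{act1}) now has order at least $\nu(\vf_a)$, so $\nu(\gamma\vf_j)\geq\nu(\vf_j)$ for all $j$. The same argument for the valuation $\gamma^{-1}\nu$ and the element $\gamma^{-1}$ gives the reverse inequality. Such elements $\gamma$, together with those having $w_\gamma=1$, generate $\Gamma$. Hence the coweight $\xi\in P^\vee$ defined by
\[
\langle\alpha_j,\xi\rangle=\nu(\vf_j)\qquad\text{for all } j
\]
depends only on the $\Gamma$-orbit of $\nu$. Put $o_\nu(uv)=-\xi$.

It is enough to check (ii) on the above generators. It is clear if $w_\gamma=1$. If $w_\gamma=s_i$, then (\ref{act2}) yields
\[
o_{\gamma\nu}(\gamma*(uv))=-\xi+\langle\alpha_i,\xi\rangle\alpha_i^\vee=s_i(-\xi).
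\]

(3) In the remaining case, $\nu(\ell_{e_m})<0$ for some $m$. Apply the construction in (2) to the opposite system of positive roots.
\end{proof}

\subsection{Divisor classes}
The group $\Gamma$ acts on $Q,P$ through $W$, and on $Q',P'$ through $W'$.

\begin{prop}\label{lattice}
There is a $\Gamma$-homomorphism $\Theta:Q\to P'$ such that, for every subgroup $H\subset\Gamma$, the maps
\[
H^1(H,Q)\to H^1(H,P)\quad\text{and}\quad H^1(H,Q)\to H^1(H,P')
\]
induced by the inclusion and by $\Theta$ have the same kernel.
\end{prop}

\begin{proof}
Let $M$ be the free abelian group on $\caV$ modulo the divisors of elements of $F^\times$. For $\chi\in Q$ and a frame $g$, put
\[
\sigma(\chi):=\sum_{\nu\in\caV}\langle\chi,o_\nu(g)\rangle\,\nu\in M.
\]
The coefficients are integers because $\chi\in Q$. By Proposition \ref{order}, the sum is finite, its class is independent of $g$, and $\sigma:Q\to M$ is $\Gamma$-equivariant.

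For $\nu\in\caV_R$ we have $o_\nu(g)\in Q^\vee$. So the same sum, taken over $\caV_R$, defines an equivariant map $P\to\Cl(R)$. It sends $\chi$ to the class of the line bundle obtained from the torsor $G\to G/T$ by means of $\chi$. Since $G$ is split, semisimple and simply connected, it has trivial Picard group and only constant units. Therefore this map is an isomorphism and $R^\times=L^\times$ (\cite{Sa}, Section 6).

We obtain a surjection $\operatorname{pr}:M\to P$ such that $\operatorname{pr}\circ\sigma$ is the inclusion. Because $R^\times=L^\times$, its kernel is the free abelian group on $\caV\setminus\caV_R$. This is a permutation module, so its first cohomology vanishes. Thus $H^1(H,M)\to H^1(H,P)$ is injective.

In the same way, $R'$ gives a map $\operatorname{pr}':M\to P'$ which is injective on $H^1(H,M)$. Set $\Theta=\operatorname{pr}'\circ\sigma$. Both kernels in the statement equal the kernel of $H^1(H,Q)\to H^1(H,M)$.
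\end{proof}

Write $Q=\bigoplus Q_i$, $P=\bigoplus P_i$ and $W=\prod W_i$ according to the simple ideals $\frg_i$ of $\frg$, and put $V_i=Q_i\otimes\bbQ$.

\begin{theorem}\label{poisson}
There is a bijection $i\mapsto j$ between the simple ideals not of type $A$ in $\frg$ and in $\frg'$, such that $V_i\simeq V'_j$ as $\Gamma$-modules and $\frg_i$, $\frg'_j$ have the same Dynkin type.
\end{theorem}

\begin{proof}
Since $\Gamma$ maps onto $W$, the $V_i$ are irreducible and pairwise non-isomorphic. The same is true of the $V'_j$. Thus $\Theta$ either kills $Q_i$, or maps it into a single $P'_j$ and induces $V_i\simeq V'_j$.

Let $w\in W_i$ be an involution, and let $H$ be the preimage of $\{1,w\}$ in $\Gamma$. For a lattice $\Lambda$ on which $H$ acts through $\{1,w\}$, inflation gives
\begin{equation}\label{H1}
H^1(H,\Lambda)=\{\chi\in\Lambda\ |\ w\chi=-\chi\}/(1-w)\Lambda.
\end{equation}

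Suppose that $\frg_i$ is not of type $A$. Its diagram contains a subdiagram of type $B_2$, $G_2$ or $D_4$. The longest element $w$ of this subdiagram acts as $-1$ on its roots. Choose simple roots $\alpha,\beta$ in it with $\langle\alpha,\beta^\vee\rangle=-1$. For $\chi\in P_i$, the number $\langle(1-w)\chi,\beta^\vee\rangle=2\langle\chi,\beta^\vee\rangle$ is even. So $\alpha\notin(1-w)P_i$. By (\ref{H1}) and Proposition \ref{lattice}, $\Theta(Q_i)\neq0$.

Hence $V_i\simeq V'_j$ for a unique $j$. This isomorphism conjugates $W_i$ to $W'_j$, as these groups are the images of $\Gamma$. So the two ideals have the same Coxeter diagram. Exchanging $R$ and $R'$ shows that $i\mapsto j$ is a bijection.

It remains to separate $B_n$ from $C_n$ for $n\geq3$. By symmetry, suppose that $\frg_i$ has type $B_n$ and $\frg'_j$ has type $C_n$. In the usual coordinates,
\[
Q_i=\bigoplus_k\bbZ\ve_k,\qquad 2P_i=2Q_i+\bbZ(\ve_1+\cdots+\ve_n),\qquad P'_j=\bigoplus_k\bbZ\ve'_k.
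\]
The map $\Theta$ takes root lines to root lines. On each side these form two $\Gamma$-orbits, of different sizes $n$ and $n(n-1)$. After permuting and changing the signs of the $\ve'_k$, we therefore have $\Theta(\ve_k)=c\,\ve'_k$ for a single integer $c$.

Apply Proposition \ref{lattice} and (\ref{H1}) with $w=-1\in W_i$. For $\chi\in Q_i$, we get $\chi\in2P_i$ if and only if $\Theta(\chi)\in2P'_j$. The choice $\chi=\ve_1$ shows that $c$ is odd. The choice $\chi=\ve_1+\cdots+\ve_n$ shows that $c$ is even, a contradiction.
\end{proof}

%
\section{Isomorphisms of enveloping skew fields}
%

In this section we turn an isomorphism of skew fields into a tame pair of models, and deduce the classification.

\subsection{Reduction modulo $p$}
We begin with a general fact.

\begin{lemma}\label{PI}
Let $C$ be a domain over a field $k$, finite as a module over a central polynomial subalgebra $C_0$ in $d$ variables. Let $\psi:C\to E$ be a $k$-homomorphism whose image generates the skew field $E$. Then the center of $E$ has transcendence degree at most $d$ over $k$. If equality holds, $\psi$ is injective.
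\end{lemma}

\begin{proof}
The field $\Frac\psi(C_0)$ is central in $E$. The algebra spanned over it by $\psi(C)$ is a finite dimensional domain, so it is a skew field and equals $E$. This gives the inequality. In the case of equality, $\psi$ is injective on $C_0$. Every nonzero ideal of $C$ meets $C_0\setminus\{0\}$, since $C$ is a domain integral over $C_0$.
\end{proof}

Now let $\frg,\frg'$ be complex reductive Lie algebras, with derived algebras $\frs,\frs'$. From here on $\frh$, $W$ and $G$ refer to $\frs$. Put $B=U(\frg)\otimes A_r$ and $B'=U(\frg')\otimes A_{r'}$, and suppose that
\[
D=\Frac B=\Frac B'.
\]
The \emph{standard generators} of $B$ are a Chevalley basis of $\frs$, a basis of the center of $\frg$, and the generators $x_j,\partial_j$ of $A_r$. They define a form of $B$ over $\bbZ$.

Every nonzero ideal of $B$ meets the center $Z(\frg)$ of $U(\frg)$ nontrivially. This follows from \cite{Di}, 4.2.2, and the fact that $A_r$ is central simple. Applying it to the ideal of denominators of a central element of $D$, we find that the center of $D$ is
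\[
K=\Frac Z(\frg)=\Frac Z(\frg').
\]
In particular, $\rk\frg=\rk\frg'=:n$. Choose polynomial generators $c_1,\ldots,c_n$ of $Z(\frg)$ and $c'_1,\ldots,c'_n$ of $Z(\frg')$ in the integral forms.

Choose a weight $\lambda$ of $\frh$, with values in an algebraic closure of $K$, such that the Verma module of highest weight $\lambda-\rho$ has the tautological central character $Z(\frs)\to K$. Then $K(\lambda)/K$ is Galois with group $W$. Choose $\lambda'$ in the same way, and put
\[
\Gamma:=\operatorname{Gal}(K(\lambda,\lambda')/K).
\]
The formulas $\gamma(\lambda)=w_\gamma^{-1}\lambda$ and $\gamma(\lambda')=(w'_\gamma)^{-1}\lambda'$ define surjections of $\Gamma$ onto $W$ and $W'$.

Write each standard generator of $B$ as a fraction of elements of $B'$, and conversely. Choose a primitive element $\theta$ of $K(\lambda,\lambda')/K$, and write $\lambda$, $\lambda'$ and all $\gamma(\theta)$ in terms of it. These expressions and the minimal polynomial of $\theta$ are defined over a finitely generated field $k_0\subset\bbC$. In particular, $D_{k_0}:=\Frac B_{k_0}=\Frac B'_{k_0}$.

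Choose a smooth finitely generated $\bbZ$-algebra with field of fractions $k_0$. For each large prime $p$, localize it at a minimal prime over $p$. We get a discrete valuation ring $\Lambda_p\subset k_0$ with uniformizer $p$; call its residue field $k$. Any given element of $k_0^\times$ is a unit in $\Lambda_p$ for almost all $p$.

The algebra $\bar B=B_{\Lambda_p}/pB_{\Lambda_p}$ is a Noetherian domain. So the $p$-adic order on $B_{\Lambda_p}$ extends to a valuation $v$ of $D_{k_0}$, with residue skew field $\Frac\bar B$. Define $\bar B'$ and $v'$ similarly. Any given nonzero element of $D_{k_0}$ has $v=v'=0$ for almost all $p$.

\begin{lemma}\label{same}
We have $\dim\frg+2r=\dim\frg'+2r'$, and $v=v'$ for almost all $p$.
\end{lemma}

\begin{proof}
For almost all $p$, the standard generators of $B'$ have $v=0$. This gives a homomorphism $\psi:\bar B'\to\Frac\bar B$. Again for almost all $p$, each standard generator of $B$ is a fraction $a^{-1}b$ with $a,b\in B'_{\Lambda_p}$ and $v(a)=0$. So the image of $\psi$ generates $\Frac\bar B$.

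The algebras $\bar B$ and $\bar B'$ are finite over their $p$-centers, which are polynomial algebras in $\dim\frg+2r$ and $\dim\frg'+2r'$ variables. By Lemma \ref{PI} and symmetry, these numbers are equal and $\psi$ is injective. Hence $v=v'$ on $B'_{\Lambda_p}$, and therefore on $D_{k_0}$.
\end{proof}

\subsection{The two models}
Let $p$ be large. Write $\bar D=\Frac\bar B=\Frac\bar B'$, and let $Z$ be its center. The reductions of the $c_j$ are algebraically independent, as are those of the $c'_j$. So the residue field of $k_0(c_1,\ldots,c_n)$ is
\[
\bar K=k(c_1,\ldots,c_n)=k(c'_1,\ldots,c'_n)\subset Z.
\]
After clearing denominators, the minimal polynomial of $\theta$ is an absolutely irreducible polynomial in $c_1,\ldots,c_n,\theta$. By the Bertini--Noether theorem it remains so for almost all $p$. Its reduction defines a Galois extension $L/\bar K$ with group $\Gamma$. This field contains the reductions of $\lambda$ and $\lambda'$, which we denote by the same letters.

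For $x,y\in Z$, choose lifts $\tilde x,\tilde y$ to the valuation ring of $v$, and put
\begin{equation}\label{modbracket}
\{x,y\}:=-p^{-1}[\tilde x,\tilde y]\bmod p.
\end{equation}
This does not depend on the lifts, and it is central by the Jacobi identity. It is a Poisson bracket on $Z$. It is $\bar K$-bilinear, because elements of $\bar K$ have central lifts. Choosing the lifts in $B_{\Lambda_p}$ or $B'_{\Lambda_p}$, we see that the centers of $\bar B$ and $\bar B'$ are closed under it.

For $a\in\frs_{\mathbb F_p}$, put $\ell_a=a^p-a^{[p]}$, and let $Z_p$ be the $k$-algebra generated by these elements. We use two known facts, valid for large $p$.
\begin{itemize}
\item[(a)] (\cite{Ve,MR}; see \cite{Pr}, Section 3.) The algebra $U(\frs_k)^G\simeq S(\frh_k)^W$ is generated by the reductions of generators of $Z(\frs)$. The center of $U(\frs_k)$ is $Z_p\otimes_{Z_p^G}U(\frs_k)^G$. The map $Z_p^G\to U(\frs_k)^G$ is induced by $h\mapsto h^p-h$ for $h\in\frh_{\mathbb F_p}$.
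\item[(b)] (\cite{KR}.) For the bracket (\ref{modbracket}), $\{\ell_a,\ell_b\}=\ell_{[a,b]}$.
\end{itemize}

Define $\mu\in\frh_{\mathbb F_p}\otimes L$ by $\kappa(h,\mu)=\lambda(h)^p-\lambda(h)$ for $h\in\frh_{\mathbb F_p}$. It is regular, since each $\lambda(\alpha^\vee)$ is transcendental over $k$, and it satisfies $\gamma(\mu)=w_\gamma^{-1}\mu$. By (a) and (b),
\[
R:=Z(\bar B)\otimes_{k[c_1,\ldots,c_n]}L=L[\caO][x_j^p,\partial_j^p\ |\ 1\leq j\leq r]
\]
is a model of type $\frs$ over $(L,\Gamma)$. Its field of fractions is $F=Z\otimes_{\bar K}L$, and $\Gamma$ acts on $F$ through $L$. In the same way, $\bar B'$ gives a model $R'\subset F$ of type $\frs'$, with the same bracket and the same action.

\begin{lemma}\label{poles}
There is a constant $\delta_0$, independent of $p$, such that for almost all $p$ we have $\nu(\ell_e)\geq-\delta_0$ for all $\nu\in\caV_{R'}$ and all Chevalley generators $e$ of $\frs$.
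\end{lemma}

The proof concerns reduced norms and does not involve the Weyl group action, so we postpone it to Section 6. By this lemma and symmetry, $(R,R')$ is tame for large $p$.

\subsection{The classification}

\begin{theorem}\label{thmA}
Let $\frg,\frg'$ be complex reductive Lie algebras. Then $D_r(\frg)\simeq D_{r'}(\frg')$ if and only if $\rk\frg=\rk\frg'$, $\dim\frg+2r=\dim\frg'+2r'$ and $\frg^\flat\simeq\frg'^\flat$.
\end{theorem}

\begin{proof}
Suppose that the skew fields are isomorphic. The two numerical conditions were obtained above. Theorem \ref{poisson}, applied to $(R,R')$ for one large $p$, gives $\frg^\flat\simeq\frg'^\flat$.

Conversely, $\frg$ is the sum of $\frg^\flat$, an abelian ideal, and ideals $\frsl(l)$. By \cite{GK},
\[
D(\frsl(l))\simeq\Frac(A_{l(l-1)/2}\otimes\bbC[y_1,\ldots,y_{l-1}]).
\]
Replacing a tensor factor by an Ore localization does not change the skew field of fractions. Hence
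\[
D_r(\frg)\simeq\Frac(U(\frg^\flat)\otimes A_m\otimes\bbC[y_1,\ldots,y_s]),
\]
where $s=\rk\frg-\rk\frg^\flat$ and $2m+s=\dim\frg+2r-\dim\frg^\flat$. The right side depends only on the three invariants in the statement.
\end{proof}

\begin{theorem}\label{thmB}
For any isomorphism $D_r(\frg)\to D_{r'}(\frg')$, the induced map of centers extends to an isomorphism $K^\flat\to K'^\flat$. The resulting isomorphism $W^\flat\to W'^\flat$ is conjugation by a linear isomorphism $\frh^\flat\to\frh'^\flat$.
\end{theorem}

\begin{proof}
Identify the two skew fields as before. Inside $K(\lambda,\lambda')$, the extension $K^\flat$ is the fixed field of the kernel of the action of $\Gamma$ on $\frh^\flat$. The same holds for $K'^\flat$ and $\frh'^\flat$. The group $\Gamma$ and its maps to $W$ and $W'$ are unchanged by reduction. So Theorem \ref{poisson} gives $\frh^\flat\simeq\frh'^\flat$ as $\Gamma$-modules, and both assertions follow.
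\end{proof}

%
\section{The skew field of $\frsp(4)$ in odd characteristic}
%

In this section we construct Weyl generators for $\frsp(4)$. The notation is independent of the previous sections.

Let $k$ be algebraically closed of characteristic $p>2$. Put $G=Sp_4(k)$, $\frg=\frsp(4,k)$, $U=U(\frg)$ and $D=\Frac U$. Recall that $U^G=k[C_2,C_4]$, where the symbols of $C_2$ and $C_4$ are the trace of the square and the determinant of the generic matrix (\cite{Ja}, 9.6).

\subsection{A triple and a doublet}
Choose root vectors $E,a,b$ of weights $2\ve_1$, $\ve_1+\ve_2$, $\ve_1-\ve_2$ with $[a,b]=E$. Let $H$ be the coroot of $2\ve_1$, and let $(e_0,h_0,f_0)$ be an $\frsl(2)$-triple for $2\ve_2$. Denote by $N_1$ the Heisenberg subgroup corresponding to $E,a,b$, and put $J=SL_2\ltimes N_1$.

We first split off the Heisenberg algebra, in the standard way (compare \cite{Pe}). The triple acts on $a,b$ by commutators with symmetrized quadratic expressions in $a,b$, divided by $E$. Subtracting these expressions gives a triple $(e,h,f)$ in $U[E^{-1}]$ which commutes with $a,b,E$. Since the construction is defined over $\bbZ[1/2]$, this triple is fixed by the group $N_1$. Put
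\[
z=(h+1)^2+4fe.
\]
The square of the generic matrix has entries of weights $\ve_1+\ve_2$ and $\ve_1-\ve_2$. Let $x,y\in U$ be their symmetrizations. They are fixed by $N_1$ and span the standard module of $SL_2$. We normalize them so that
\[
[e,x]=[f,y]=0,\quad [f,x]=y,\quad [e,y]=x,\quad [h,x]=x,\quad [h,y]=-y.
\]
Modulo the subalgebra generated by $E,a,b,H,e_0,h_0,f_0$, the elements $x$ and $y$ are $E$ times nonzero root vectors of weights $-\ve_1+\ve_2$ and $-\ve_1-\ve_2$.

The elements
\[
I_1=[x,y],\qquad I_2=2(xy+yx)h+4y^2e-4x^2f-2[x,y]
\]
are $J$-invariant and have weight $2\ve_1$. An expression like $I_2$ occurs in the center of the infinitesimal Hecke algebra of $\frsl(2)$; see \cite{Ti2}.

\begin{lemma}\label{invariants}
Both $I_1$ and $I_2$ lie in $E\,k[z,C_2,C_4]$.
\end{lemma}

\begin{proof}
Filter $U[E^{-1}]$ by degree and denote symbols by bars. The group $N_1$ acts freely on the open set $E\neq0$ of $\frg^*$, with slice $a=b=H=0$. Restricting to this slice, we find that
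\[
S(\frg)[E^{-1}]^{N_1}=k[E^{\pm1},\bar e,\bar h,\bar f,\bar x,\bar y,\bar C_2].
\]
The joint $SL_2$-invariants of a binary quadratic form and a linear form are generated by the discriminant and the resultant. Here they are $\bar z$ and $\bar I_2$. Expanding the determinant on the slice shows that $\bar C_4$ is a nonzero multiple of $\bar I_2/E$ modulo $k[\bar z,\bar C_2]$. Hence
\[
S(\frg)[E^{-1}]^J=k[E^{\pm1},\bar z,\bar C_2,\bar C_4].
\]
The symbol of a nonzero $J$-invariant of weight $2\ve_1$ thus lies in $E\,k[\bar z,\bar C_2,\bar C_4]$, and has positive degree. The lemma follows by subtracting lifts and using induction on the degree.
\end{proof}

\subsection{Weyl generators}
Put
\[
u=x(h+1)+2ye,\qquad m=x^{-1}u,\qquad \psi=z-m^2.
\]
Then $[e,u]=0$, $[h,u]=u$ and $[f,u]=y(1-h)+2xf$. The commutation rules above give
\begin{align}
zx&=x(z+1)+2u,& zu&=u(z+1)+2xz,\label{sp1}\\
ux&=xu+x^2-2I_1e,& u^2&=xu+x^2z+I_2e.\label{sp2}
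\end{align}
For the second identity in (\ref{sp1}), use $zy=[f,zx]=y(z+1)+2[f,u]$. For the second in (\ref{sp2}), use $u^2=xu(h+2)+2yue$.

From (\ref{sp1}) we get $x^{-1}zx=z+1+2m$ and $(z+1+2m)m=m(z+1)+2z$. Therefore
\begin{equation}\label{sp3}
[\psi,m]=2\psi.
\end{equation}
Substituting $u^2=(ux)m$ in (\ref{sp2}) gives
\begin{equation}\label{sp4}
x^2\psi=-(I_2+2I_1m)e.
\end{equation}
The right side has symbol $-\bar I_2\bar e$, so $\psi\neq0$.

\begin{theorem}\label{thmC}
There is an isomorphism $D\simeq\Frac(A_4(k)\otimes k[C_2,C_4])$ which fixes $C_2$ and $C_4$.
\end{theorem}

\begin{proof}
Let $D_0$ be the skew subfield generated over $k$ by $m,\psi,C_2,C_4$. It commutes with $a,b,E,e,h,H,h_0$. By (\ref{sp4}) and Lemma \ref{invariants},
\[
\varrho:=x^2(Ee)^{-1}\in D_0.
\]
Let $\tau$ be the map $d\mapsto x^{-1}dx$. We have
\[
\tau(z)=z+1+2m,\qquad \tau(m)=m+1-2\varrho^{-1}I_1E^{-1},
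\]
so $\tau$ preserves $D_0$. On $D_0$, its square is conjugation by $\varrho$. Thus $\tau$ is an automorphism of $D_0$, and $\tau^2$ is trivial on the center $Z_0$ of $D_0$.

The dimension of $D$ over its center $Z(D)$ is a power of $p$. So the field $Z_0Z(D)$ has odd degree over $Z(D)$, and has no automorphism of order two over $Z(D)$. Hence $\tau$ is trivial on $Z_0$. Since $D_0$ is finite dimensional over $Z_0$, the Skolem--Noether theorem gives $c\in D_0^\times$ such that $s:=xc$ commutes with $D_0$.

Put $H'=H-h_0$ and consider the pairs
\[
(a,\,bE^{-1}),\qquad (H',\,E),\qquad (h,\,s),\qquad (\psi,\,m).
\]
Elements from different pairs commute. Within the pairs we have (\ref{sp3}) and
\[
[a,bE^{-1}]=1,\qquad [H',E]=2E,\qquad [h,s]=s.
\]
Each pair therefore yields Weyl generators, and we obtain a homomorphism $A_4(k)\otimes k[C_2,C_4]\to D$.

The skew subfield generated by its image contains $D_0$, $x=sc^{-1}$ and $e=E^{-1}\varrho^{-1}x^2$. From $z$ and $u=xm$ we recover $f$ and $y$. We then recover $e_0,h_0,f_0,H$ and the root vectors of weights $-\ve_1\pm\ve_2$. Together with $a$ and $b$, these generate $\frg$. So the image generates $D$. The homomorphism is injective by Lemma \ref{PI} with $d=10$.
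\end{proof}

\begin{remark}
The characteristic is used to make $\tau$ inner. The argument is specific to $\frsp(4)$, and we do not decide the modular conjecture for $\frsp(2n)$ with $n\geq3$, or for the other types.
\end{remark}

%
\section{The proof of Lemma \ref{poles}}
%

In this section we return to the notation of Section 4.

\subsection{Degrees of reduced norms}
Put $\mathcal B=\bar B'\otimes_{k[c'_1,\ldots,c'_n]}\bar K$. This is the tensor product of $A_{r'}$ with the quotient of $U(\frs'_{\bar K})$ by a central character. Filter it by giving degree $0$ to $\bar K$, and degree $1$ to $\frs'$ and the generators of $A_{r'}$.

For large $p$, the basic invariants of $\frs'$ form a regular sequence and generate the ideal of the nilpotent cone $\caN$, which is geometrically integral (\cite{Ve}). Hence
\[
\operatorname{gr}\mathcal B=\bar K[\caN\times\bbA^{2r'}]
\]
is a domain, and the degree extends to a homomorphism $\deg:\bar D^\times\to\bbZ$.

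The center $C$ of $\mathcal B$ satisfies $C\otimes_{\bar K}L=R'$, so it is normal. It is generated over $\bar K$ by the $\ell'_a$ and the $p$-th powers of the generators of $A_{r'}$. For nonzero $\phi\in C$, let $|\phi|$ be the least degree of a polynomial in these generators which represents $\phi$. Finally, let $q^2=\dim_Z\bar D$, and let $\Nrd:\bar D\to Z$ be the reduced norm.

\begin{lemma}\label{norm}
If $0\neq a\in\mathcal B$, then $\Nrd(a)\in C$ and $p\,|\Nrd(a)|=q\deg a$.
\end{lemma}

\begin{proof}
The element $a$ is integral over the normal ring $C$, so $\Nrd(a)\in C$. By Wedderburn's factorization theorem, $\Nrd(a)$ is a product of $q$ conjugates of $a$. Therefore $\deg\Nrd(a)=q\deg a$.

It remains to show that $\deg\phi=p|\phi|$ for nonzero $\phi\in C$. Represent $\phi$ by a polynomial of least degree. Its top homogeneous part does not vanish on $\caN\times\bbA^{2r'}$. Otherwise it would lie in the ideal of the basic invariants, which are constant on $\caO'$, and the degree could be lowered. The symbols of the generators of $C$ are the $p$-th powers of the coordinates. So the component of $\phi$ in degree $p|\phi|$ of $\operatorname{gr}\mathcal B$ is the pullback of this top part by the Frobenius map of $\caN\times\bbA^{2r'}$. It is nonzero.
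\end{proof}

\subsection{Proof of Lemma \ref{poles}}
Let $e$ be a Chevalley generator of $\frs$. In characteristic zero, write $e=a^{-1}b$ with $a,b\in B'_{k_0}$. Let $\delta$ bound the degree of $a$ in the standard generators, for all $e$ at once. For almost all $p$, this identity reduces to an identity in $\bar D$, with $a,b$ nonzero elements of $\mathcal B$ and $\deg a\leq\delta$.

The orbit $\caO'$ is cut out by equations whose degrees have product $|W'|$. So $\caO'\times\bbA^{2r'}$ has degree at most $|W'|$. By B\'ezout's theorem, a nonzero $\phi\in C$ vanishes to order at most $|W'|\,|\phi|$ along any prime divisor. Lemma \ref{norm} now gives
\[
\nu(\Nrd a)\leq\frac{q\,\delta\,|W'|}{p},\qquad \nu(\Nrd b)\geq0\qquad(\nu\in\caV_{R'}).
\]
Since $\ell_e=e^p$ is central, $\ell_e^{\,q}=\Nrd(e)^p$. Thus
\[
\nu(\ell_e)=\frac pq\big(\nu(\Nrd b)-\nu(\Nrd a)\big)\geq-\delta\,|W'|,
\]
and we may take $\delta_0=\delta\,|W'|$.\qed

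\end{document}
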